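\documentclass[12pt]{article}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathrm L}
\newcommand{\inv}{^{-1}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\hR}{h^{\mathrm{Rok}}}
\newcommand{\hs}{h^{\mathrm{sof}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\title{On the entropy of boundedly orbit equivalent\\ actions of free groups}
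\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that Rokhlin entropy, sofic entropy and naive entropy all fail to be invariants of bounded orbit equivalence for free ergodic actions of non-abelian free groups. This answers questions of Austin and of Bowen. Every pair of non-negative reals occurs as the Rokhlin and sofic entropies of two boundedly orbit equivalent actions, and no choice of sofic approximation restores the invariance.

We also describe the values taken by Rokhlin entropy on the bounded orbit equivalence class of any free ergodic action of finite entropy. They form an interval whose left endpoint is the positive part of the $f$-invariant, and which is unbounded as soon as the $f$-invariant is finite. The proofs consist in storing information in the cocycles of elements of $\LL^1$ full groups.
\end{abstract}

\tableofcontents

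\section{Introduction}

\subsection{Entropy and orbit equivalence}

Entropy is a conjugacy invariant which cannot be read off the orbits of an action: by the theorems of Dye and Ornstein--Weiss \cite{Dye,OW}, all free ergodic measure-preserving actions of infinite amenable groups are orbit equivalent. The picture changes once the orbit equivalence is required to respect the geometry of the orbits.

Let $\alpha$ and $\beta$ be free measure-preserving actions of finitely generated groups on a standard probability space $(X,\mu)$, and assume that they have the same orbits. Two cocycles $c$ and $c'$ are then defined by
$$\alpha(g)x=\beta(c(g,x))x\quad\text{and}\quad\beta(h)x=\alpha(c'(h,x))x.$$
The orbit equivalence is called \textbf{integrable} if the word lengths of all the maps $c(g,\cdot)$ and $c'(h,\cdot)$ are integrable, and \textbf{bounded} if they are bounded. Actions on different spaces are integrably (or boundedly) orbit equivalent if they have conjugates which are.

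Austin proved that for finitely generated amenable groups, integrable orbit equivalence preserves entropy \cite{Austin}. He then asked whether, for general groups, a bounded or integrable (stable) orbit equivalence forces some relation between the Rokhlin entropies \cite[Question 10.1]{Austin}, and whether sofic approximations can be chosen so that it forces some relation between the sofic entropies \cite[Question 10.2]{Austin}. In his survey, Bowen asks about the invariance under integrable orbit equivalence of Rokhlin entropy, of $\Sigma$-entropy, of the supremum $\hs$ of all $\Sigma$-entropies, of naive entropy and of the $f$-invariant \cite[Sec.~4.6.3]{BowenSurvey}.

The progress made since then has been in the positive direction. Kerr and Li proved that $\hs$ is invariant for groups with a w-normal amenable subgroup which is neither locally finite nor virtually cyclic \cite{KL21}, and they treated a class of actions of direct products in \cite{KL23}. They also showed that their method cannot apply to free groups. For these groups, Bowen and Lin proved that bounded orbit equivalence preserves the $f$-invariant \cite{BL}. As far as we know, the only bounded orbit equivalences known to change entropy come from Vershik's theorem on locally finite groups \cite{Vershik}, which are not finitely generated.

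We give a negative answer to the above questions for every notion of entropy other than the $f$-invariant. Throughout the paper, $\FF_r$ is the free group of finite rank $r\geq2$.

\begin{thm}[see Thm.~\ref{thm:pairs}]\label{thmi:pairs}
For all $s,t\in[0,+\infty)$, there are boundedly orbit equivalent free ergodic actions $\alpha$ and $\beta$ of $\FF_r$ and a sofic approximation $\Sigma$ such that
$$\hR(\alpha)=\hs(\alpha)=h_\Sigma(\alpha)=t\quad\text{and}\quad\hR(\beta)=\hs(\beta)=h_\Sigma(\beta)=s.$$
\end{thm}

The same holds for $\Lambda*\Z$ whenever $\Lambda$ is infinite, finitely generated and residually finite. The construction is continuous, so it also shows that topological sofic entropy is not an invariant of continuous orbit equivalence (Corollary~\ref{cor:top}).

One could still hope that a well chosen sofic approximation, for instance a random one, behaves better. This is ruled out by Bernoulli shifts, whose $\Sigma$-entropy is the entropy of the base for every $\Sigma$.

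\begin{thm}[see Thm.~\ref{thm:bernoulli}]\label{thmi:bernoulli}
Let $R>0$. Every non-trivial Bernoulli shift of $\FF_r$ with finite base is boundedly orbit equivalent to a free action $\beta$ such that for every sofic approximation $\Sigma$, either $h_\Sigma(\beta)=-\infty$ or $h_\Sigma(\beta)\geq R$.
\end{thm}

For non-amenable groups, naive entropy only takes the values $0$ and $+\infty$. Even this dichotomy is not preserved.

\begin{thm}[see Thm.~\ref{thm:naive}]\label{thmi:naive}
There are two boundedly orbit equivalent free ergodic actions of $\FF_r$ whose naive entropies are $0$ and $+\infty$.
\end{thm}

\subsection{A generator theorem for the \texorpdfstring{$f$}{f}-invariant}

Given a free ergodic action $\alpha$ of $\FF_r$, let $\mathcal E(\alpha)$ be the set of Rokhlin entropies of the free $\FF_r$-actions which are boundedly orbit equivalent to $\alpha$. Since the $f$-invariant is at most the Rokhlin entropy, the theorem of Bowen and Lin provides a lower bound for this set. Our main result says that this bound is always optimal, and that there is no upper bound when the $f$-invariant is finite.

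\begin{thm}[see Thm.~\ref{thm:range}]\label{thmi:range}
Let $\alpha$ be a free ergodic action of $\FF_r$ of finite Rokhlin entropy. Then $\mathcal E(\alpha)$ is a subinterval of $[0,+\infty)$ and
$$\inf\mathcal E(\alpha)=\max(f(\alpha),0).$$
If $f(\alpha)>-\infty$, then $\mathcal E(\alpha)$ is unbounded.
\end{thm}

For instance, a Bernoulli shift of base entropy $h\in(0,+\infty)$ has $\mathcal E(\alpha)=[h,+\infty)$. One can read Theorem~\ref{thmi:range} as a generator theorem: when the $f$-invariant is non-negative, it is the infimum of the entropies of generating partitions, provided that the orbits may first be rewired in a bounded way.

\subsection{Storing information in a full group}

Our constructions are related to Le Ma\^itre's work on the $\LL^1$ full group $[T]_1$ of a transformation $T$, which consists of the transformations $U(x)=T^{c_U(x)}(x)$ whose cocycle $c_U$ is integrable \cite{LM1}. He shows that for $T$ ergodic, $[T]_1$ is topologically finitely generated exactly when $T$ has finite entropy. There, as here, cocycles carry entropy: their partitions have finite entropy, and finitely many of them can generate the whole $\sigma$-algebra.

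In a free group, this information can be moved into the action itself. If $T$ and $S$ generate a free action of $\FF_2$ and $U\in[T]_1$ has a bounded cocycle, then $T$ and $SU$ generate a boundedly orbit equivalent free action. Suppose that a partition has been decoded using $T$ alone. Looking at it through $SU$, we read a message which was written by the choice of $U$ and for which no generating partition has to pay. This lowers the entropy, and the reverse operation raises it. The paths by which Le Ma\^itre proves that the derived $\LL^1$ full group is connected then yield the intermediate values.

Several other ideas have an earlier source. Replacing $S$ by $SU$ is an edge slide in the sense of Miller and Tserunyan \cite{MT}, and it was recently used in this form by Wr\'obel \cite{Wrobel}. Permutations of the levels of towers were used by Correia to change the entropy of $\Z$-actions under non-integrable orbit equivalences \cite{Correia}. Finally, the accounting behind Theorem~\ref{thmi:range} is that of ``bits-back'' coding in data compression \cite{HvC}.

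\subsection{Outline}

Section~\ref{sec:prelim} recalls the notions of entropy that we use. In Section~\ref{sec:slides} we study slides, and show that finitely many of them make a generator ergodic. Theorems~\ref{thmi:pairs} and~\ref{thmi:bernoulli} are proved in Section~\ref{sec:sofic}, Theorem~\ref{thmi:range} in Section~\ref{sec:rokhlin} and Theorem~\ref{thmi:naive} in Section~\ref{sec:naive}. These three sections are independent of each other. Some open questions are listed in Section~\ref{sec:further}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Observables and towers}

Actions are measure-preserving actions on standard probability spaces, and null sets are neglected. We fix a basis $a_1,\dots,a_r$ of $\FF_r$ and write $\alpha=(T_1,\dots,T_r)$ when $\alpha(a_i)=T_i$.

An \textbf{observable} is a measurable map $p$ from $X$ to a countable set, and it is \textbf{finite} when this set is finite. We write $H(p)$ for its Shannon entropy, $I(p;q)=H(p)-H(p\mid q)$ for mutual information, and $h(T,p)$ for the entropy rate of $p$ under a transformation $T$. An observable is \textbf{generating} for an action if its translates generate the whole $\sigma$-algebra.

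A \textbf{tower} of height $L$ and base $D$ for $T$ is a union of disjoint sets $D,TD,\dots,T^{L-1}D$. By the strong form of Rokhlin's lemma, if $T$ is aperiodic and $\mu(G)>1-\delta$, then there are towers of any height whose measure is at least $1-2\delta$ and whose base is contained in $G$.

The next lemma provides observables which take many values but cost almost nothing.

\begin{lem}\label{lem:counter}
Let $T$ be aperiodic and let $k\geq2$. There are a set $B$ with $\mu(B)\leq1/k$ and a finite observable $q$, measurable with respect to the $T$-translates of $B$, such that $H(q)\geq\log k$ and $H(q\circ T\mid q)\leq\log2$.
\end{lem}
\begin{proof}
Take $B$ maximal up to null sets such that $B,\dots,T^{k-1}B$ are disjoint. Then $q(x)=\min\{n\geq0:T^{-n}x\in B\}$ is less than $2k$. It takes each value with probability at most $\mu(B)\leq 1/k$, and $q(Tx)\in\{0,q(x)+1\}$.
\end{proof}

\subsection{Four notions of entropy}

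Let $\alpha$ be an action of a countably infinite group $\Gamma$. When $\alpha$ is ergodic, its \textbf{Rokhlin entropy} $\hR(\alpha)$ is the infimum of $H(p)$ over generating observables $p$. By Seward's theorem \cite{Seward}, a free ergodic action of finite Rokhlin entropy has a finite generating observable.

Let $\Sigma=(\sigma_n:\Gamma\to\Sym(V_n))$ be a sofic approximation, let $p:X\to A$ be a finite observable, let $K\subseteq\Gamma$ be a finite set containing the identity and let $\delta>0$. A map $\varphi:V_n\to A$ is a \textbf{$(K,\delta)$-microstate} for $p$ if, for $v$ uniform in $V_n$, the law of $(\varphi(\sigma_n(g)v))_{g\in K}$ is within $\delta$ of that of $(p\circ\alpha(g))_{g\in K}$ in total variation. Put
$$h_\Sigma(\alpha,p)=\inf_{K,\delta}\limsup_{n\to+\infty}\frac1{\abs{V_n}}\log\#\{(K,\delta)\text{-microstates }V_n\to A\}.$$
Bowen proved that this quantity is the same for all finite generating observables \cite{BowenSofic}. It is the \textbf{$\Sigma$-entropy} $h_\Sigma(\alpha)$, and we let $\hs(\alpha)=\sup_\Sigma h_\Sigma(\alpha)$. One has $h_\Sigma(\alpha)\leq H(p)$ for every generating observable $p$, finite or not \cite{BowenSofic,KL11}, so that $\hs\leq\hR$. Our lower bounds come from the following variant of Bowen's computation for Bernoulli shifts.

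\begin{lem}\label{lem:labels}
Let $(y,w)$ be a finite generating observable for $\alpha$, and let $\mathcal Y$ be the $\sigma$-algebra generated by the translates of $y$. Assume that the translates of $w$ are independent conditionally on $\mathcal Y$, and that the conditional law of $w$ given $\mathcal Y$ is a function $\nu_y$ of $y$. If $h_\Sigma(\alpha,y)\neq-\infty$, and in particular if $h_\Sigma(\alpha)\neq-\infty$, then $h_\Sigma(\alpha)\geq H(w\mid y)$.
\end{lem}
\begin{proof}
Fix $K$ and $\delta$, and let $m$ be the number of values of $w$. For infinitely many $n$, there is a $(K,\delta/2)$-microstate $\varphi$ for $y$ on $V_n$. Draw independent labels $\psi(v)$ with respective laws $\nu_{\varphi(v)}$. For all but $o(\abs{V_n})$ vertices $v$, the points $\sigma_n(g)v$, $g\in K$, are distinct. So the expected frequencies of the $K$-patterns of $(\varphi,\psi)$ are within $\delta/2+o(1)$ of the law of the $K$-pattern of $(y,w)$. Each frequency has variance $O(1/\abs{V_n})$, hence $(\varphi,\psi)$ is a $(K,\delta)$-microstate with probability $1-o(1)$. If $N$ is the number of these microstates, the entropy of the random map $\psi$ therefore satisfies
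$$\log N+o(\abs{V_n})\geq H(\psi)=\sum_vH(\nu_{\varphi(v)})\geq\abs{V_n}\big(H(w\mid y)-\delta\log m\big).$$
We conclude by letting $\delta$ tend to $0$.
\end{proof}

For an action $\alpha=(T_1,\dots,T_r)$ of $\FF_r$ and an observable $p$ of finite entropy, let
$$F(\alpha,p)=H(p)-\sum_{i=1}^rI(p;p\circ T_i).$$
Bowen proved that when $p$ is generating, the infimum of $F$ over the joins of the translates of $p$ along balls does not depend on $p$ \cite{BowenF}. This is the \textbf{$f$-invariant} $f(\alpha)$. Thus $f(\alpha)\leq F(\alpha,p)$ for every generating $p$ of finite entropy, and if finite generating observables exist, then $f(\alpha)$ is the infimum of $F(\alpha,p)$ over them.

\begin{thm}[Bowen--Lin, {\cite[Thm.~1.1]{BL}}]\label{thm:BL}
If two free actions of $\FF_r$ with finite generating observables are boundedly orbit equivalent, then they have the same $f$-invariant.
\end{thm}

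Lastly, the \textbf{naive entropy} of an action $\alpha$ of $\Gamma$ is
$$\sup_{p\text{ finite}}\ \inf_K\frac1{\abs K}H\big((p\circ\alpha(g))_{g\in K}\big),$$
where $K$ ranges over the non-empty finite subsets of $\Gamma$. It equals $0$ or $+\infty$ when $\Gamma$ is not amenable (see \cite{Burton}).

\section{Slides}\label{sec:slides}

\subsection{Definition and first properties}

Let $\Gamma=\Lambda*\langle b\rangle$, where $\Lambda$ is finitely generated and $b$ has infinite order, and let $\alpha$ be a free action of $\Gamma$. Denote by $[\Lambda]_\infty$ the group of measure-preserving transformations of the form $U(x)=\alpha(c_U(x))x$, where the \textbf{cocycle} $c_U:X\to\Lambda$ takes finitely many values. It is a subgroup of the $\LL^1$ full group of the $\Lambda$-action.

\begin{df}
The \textbf{slide} of $\alpha$ by $U\in[\Lambda]_\infty$ is the action $\alpha^U$ which agrees with $\alpha$ on $\Lambda$ and satisfies $\alpha^U(b)=\alpha(b)U$. The slide is \textbf{periodic} if all the orbits of $U$ are finite.
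\end{df}

In $\FF_r$, any element of the basis can play the role of $b$, the group $\Lambda$ being generated by the other ones. The following lemma is essentially contained in \cite{MT}.

\begin{lem}\label{lem:slide}
The action $\alpha^U$ is free, and the identity map is a bounded orbit equivalence between $\alpha$ and $\alpha^U$. Moreover, if $\alpha(g)x=\alpha^U(g')x$, then the normal forms of $g$ and $g'$ contain the same number of letters $b^{\pm1}$.
\end{lem}
\begin{proof}
We have $\alpha^U(b)x=\alpha(bc_U(x))x$ and $\alpha(b)x=\alpha^U(bc_{U\inv}(x))x$, so the orbits are the same and the cocycles are bounded.

Consider the multigraph whose vertices are the $\Lambda$-orbits and which has, for each $x\in X$, an edge from the $\Lambda$-orbit of $x$ to that of $\alpha(b)x$. Since $\Lambda$ acts freely, the non-backtracking paths from the $\Lambda$-orbit of $x$ to that of $y$ are in bijection with the elements $g$ such that $\alpha(g)x=y$, and the length of the path is the number of letters $b^{\pm1}$ in $g$. In particular, the freeness of the action amounts to this multigraph being a forest. Now the edge indexed by $x$ for $\alpha^U$ has the same endpoints as the edge indexed by $Ux$ for $\alpha$, so both actions define the same multigraph.
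\end{proof}

The next lemma says that only the cocycle can be responsible for a change of entropy. This principle goes back to Rudolph and Weiss \cite{RW}; see \cite{AS} for Rokhlin entropy.

\begin{lem}\label{lem:cocycle}
Let $\mathcal F$ be a $\Lambda$-invariant $\sigma$-algebra for which $c_U$ is measurable. Then $\mathcal F$ is $\alpha$-invariant if and only if it is $\alpha^U$-invariant. In particular, if $\alpha$ is ergodic and has finite Rokhlin entropy, then $\abs{\hR(\alpha)-\hR(\alpha^U)}\leq H(c_U)$.
\end{lem}
\begin{proof}
The transformation $U$ is obtained by pasting elements of $\alpha(\Lambda)$ along an $\mathcal F$-measurable partition, so $U$ and $U\inv$ preserve $\mathcal F$. This gives the first statement. It follows that if $p$ is generating for one of the two actions, then $(p,c_U)$ is generating for both.
\end{proof}

We now use the paths from the proof in \cite{LM1} that the derived $\LL^1$ full group is connected.

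\begin{prop}\label{prop:ivt}
Let $\alpha$ be free ergodic of finite Rokhlin entropy, and let $\beta$ be obtained from $\alpha$ by finitely many periodic slides. Every number between $\hR(\alpha)$ and $\hR(\beta)$ is the Rokhlin entropy of a free action which is boundedly orbit equivalent to $\alpha$.
\end{prop}
\begin{proof}
It is enough to treat the case $\beta=\alpha^U$ with $U$ periodic. By cutting a fundamental domain of $U$, we get an increasing family $(A_t)_{t\in[0,1]}$ of $U$-invariant sets with $\mu(A_t)=t$. Let $U_t$ be equal to $U$ on $A_t$ and to the identity elsewhere. For $s<t$, the action $\alpha^{U_t}$ is the slide of $\alpha^{U_s}$ by $U_s\inv U_t$, whose cocycle takes values in a fixed finite set and is trivial outside a set of measure $t-s$. By Lemma~\ref{lem:cocycle}, the map $t\mapsto\hR(\alpha^{U_t})$ is continuous.
\end{proof}

Soficity of a free action only depends on its orbits \cite{EL,Paunescu}. Here is the case that we need.

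\begin{lem}\label{lem:sofic}
Let $\alpha$ be free ergodic of finite Rokhlin entropy. If $\hs(\alpha)\neq-\infty$, then $\hs(\alpha^U)\neq-\infty$.
\end{lem}
\begin{proof}
Let $y$ be a finite observable which determines $c_U$, say $c_U=c\circ y$, and which is generating for both actions. Take a sofic approximation $(\sigma_n)$ with better and better microstates $\varphi_n$ for $(\alpha,y)$. The injectivity of $U$ is a condition on a finite pattern of $y$, so the map $v\mapsto\sigma_n(c(\varphi_n(v)))v$ agrees with a permutation $u_n$ outside $o(\abs{V_n})$ points. Define $\sigma'_n$ through normal forms by $\sigma'_n=\sigma_n$ on $\Lambda$ and $\sigma_n'(b)=\sigma_n(b)u_n$.

For $g\in\Gamma$ we have $\alpha^U(g)x=\alpha(\kappa(g,x))x$, where $\kappa(g,x)$ is a function of a finite pattern of $y$ around $x$. Outside $o(\abs{V_n})$ points, the same function of the pattern of $\varphi_n$ expresses $\sigma'_n(g)$ in terms of $\sigma_n$. Since $\kappa$ is a cocycle and $\kappa(g,x)\neq1$ for $g\neq1$, it follows that $(\sigma'_n)$ is a sofic approximation, on which the $\varphi_n$ are better and better microstates for $(\alpha^U,y)$.
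\end{proof}

\subsection{Making a generator ergodic}

Miller and Tserunyan proved that every free ergodic action of $\FF_r$ is orbit equivalent to one whose generators are ergodic \cite{MT}. We need one ergodic generator, but through a bounded orbit equivalence. As in \cite{Wrobel}, we combine the Baire category theorem with the random colourings of Ab\'ert and Weiss \cite{AW}. Following \cite{LM1}, when $A\cap TA=\emptyset$ we write $I_{T,A}$ for the involution equal to $T$ on $A$, to $T\inv$ on $TA$ and to the identity elsewhere.

\begin{prop}\label{prop:ergodic}
Let $\alpha=(T_1,\dots,T_r)$ be free and ergodic. There are sets $A_2,\dots,A_r$ such that $T_1I_{T_2,A_2}\cdots I_{T_r,A_r}$ is ergodic. In particular, $r-1$ periodic slides make the first generator ergodic.
\end{prop}
\begin{proof}
The tuples $A=(A_2,\dots,A_r)$ with $A_i\cap T_iA_i=\emptyset$ form a complete metric space for the distance $\sum_i\mu(A_i\bigtriangleup A_i')$. Let $S_A=T_1I_{T_2,A_2}\cdots I_{T_r,A_r}$. Given a bounded real function $u$ of mean zero and $\epsilon>0$, the set
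$$O(u,\epsilon)=\Big\{A:\ \Big\lVert\frac1n\sum_{j<n}u\circ S_A^j\Big\rVert_2^2<\epsilon\text{ for some }n\geq1\Big\}$$
is open. If $A$ belongs to $O(u,1/m)$ for all $m$ and all $u$ in a countable $\LL^2$-dense family, then $S_A$ is ergodic. So it suffices to prove that $O(u,\epsilon)$ is dense.

Fix $A$ and $\delta\in(0,1)$. Given a colouring $\eta:X\to\{0,\dots,r\}$, let $E=\{\eta\neq0\}$ and
$$A_i^\eta=\big(A_i\setminus(E\cup T_iE\cup T_i\inv E)\big)\cup\{x:\eta(x)=i\text{ and }\eta(T_ix)\neq i\}.$$
Then $A_i^\eta\cap T_iA_i^\eta=\emptyset$ and $\mu(A_i\bigtriangleup A_i^\eta)\leq3\mu(E)$. Let $\nu$ give mass $1-\delta$ to the colour $0$ and mass $\delta/r$ to each other colour.

We first make this construction in the product of $\alpha$ with the Bernoulli shift of base $\nu$, with $\eta$ the coordinate at the identity. It yields a measure-preserving transformation $\tilde S$. Let $x_j$ be the $X$-coordinate of the image of a random point under $\tilde S^j$, and let $\Lambda=\langle a_2,\dots,a_r\rangle$. The point $x_{j+1}$ is determined by $x_j$ and by the colours on its $\Lambda$-orbit. These $\Lambda$-orbits are pairwise distinct, because the element carrying $x_0$ to $x_j$ has total exponent $j$ in $a_1$. Hence $(x_j)$ is a stationary Markov chain on $(X,\mu)$.

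This chain moves from $x$ to $T_1x$ when the $\Lambda$-ball of radius $3$ around $x$ has colour $1$. It moves to $T_1T_ix$ when $x$ has colour $i\geq2$ and the rest of the ball has colour $1$. These events have positive probability. If $v\in\LL^2(X,\mu)$ is fixed by the Markov operator, then $\mathbb E\abs{v(x_1)-v(x_0)}^2=0$. So $v$ is invariant under $T_1$ and the $T_1T_i$, and is thus constant. By the mean ergodic theorem for the Markov operator, we can fix $n$ such that $\mathbb E\lvert\frac1n\sum_{j<n}u(x_j)\rvert^2<\epsilon/4$.

There is a finite set $K\subseteq\FF_r$ such that $x_0,\dots,x_{n-1}$ only depend on $x_0$ and on the colours of $\alpha(K)x_0$. By freeness, there is a finite partition of $X$ which separates the points of $\alpha(K)x$ for all $x$ outside a set of arbitrarily small measure. Colour its pieces independently with law $\nu$. If the exceptional set is small enough, the resulting random colouring $\eta$ of $X$ satisfies
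$$\mathbb E\Big\lVert\frac1n\sum_{j<n}u\circ S_{A^\eta}^j\Big\rVert_2^2<\frac\epsilon3\quad\text{and}\quad\mathbb E\sum_i\mu(A_i\bigtriangleup A_i^\eta)\leq3r\delta.$$
By Markov's inequality, some $A^\eta$ lies in $O(u,\epsilon)$ at distance at most $9r\delta$ from $A$.
\end{proof}

\section{Sofic entropy}\label{sec:sofic}

\subsection{Every pair of entropies occurs}

\begin{thm}\label{thm:pairs}
Let $\Lambda$ be an infinite finitely generated residually finite group, let $\Gamma=\Lambda*\Z$ and let $0\leq s\leq t<+\infty$. There are boundedly orbit equivalent free ergodic actions $\alpha$ and $\beta$ of $\Gamma$ and a sofic approximation $\Sigma$ such that
$$\hR(\alpha)=\hs(\alpha)=h_\Sigma(\alpha)=t\quad\text{and}\quad\hR(\beta)=\hs(\beta)=h_\Sigma(\beta)=s.$$
\end{thm}
\begin{proof}
Let $b$ generate the factor $\Z$. Being a free product of residually finite groups, $\Gamma$ has a decreasing sequence $(N_n)$ of finite index normal subgroups with trivial intersection. It acts freely and ergodically on $Y=\varprojlim\Gamma/N_n$ with its Haar measure. Let $\pi_n:Y\to\Gamma/N_n$ be the projection.

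All the $\Lambda$-orbits in $\Gamma/N_n$ have cardinality $L_n=[\Lambda:\Lambda\cap N_n]$, which tends to infinity. Pick one point in each of them, and let $D_n\subseteq Y$ be the preimage of the resulting set. It has measure $1/L_n$ and meets every $\Lambda$-orbit.

\begin{claim}
For every $\epsilon>0$, there is an observable $\chi$ on $Y$ with $H(\chi)\leq\epsilon$ whose $\Lambda$-translates generate the $\sigma$-algebra of $Y$.
\end{claim}

Indeed, for $n\geq1$ let $\chi_n$ be equal to $\pi_n$ on $D_{m(n)}$ and to an extra symbol elsewhere, where $m(n)$ is so large that $H(\chi_n)$ and $1/L_{m(n)}$ are less than $2^{-n}\epsilon$. As $\pi_n$ is equivariant, it is measurable with respect to the $\Lambda$-translates of $\chi_n$. By the Borel--Cantelli lemma, $\chi=(\chi_n)_{n\geq1}$ takes countably many values, and it proves the claim.

Let $A$ and $A'$ be finite probability spaces of entropies $t-s$ and $s$. Let $\alpha$ be the product action on $X=Y\times A^\Gamma\times A'^\Gamma$, which is free and ergodic. Denote by $p:X\to A$ and $p':X\to A'$ the coordinates at the identity, and view $\pi_n$, $D_n$ and $\chi$ as defined on $X$.

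Fix $n$ such that $L=L_n$ satisfies $L!\geq\abs A^L$, an injection $v\mapsto\sigma_v$ from $A^L$ to $\Sym(L)$, and representatives $\lambda_1,\dots,\lambda_L$ of $\Lambda/(\Lambda\cap N_n)$. The sets $\lambda_jD_n$ partition $X$, so we can define $U\in[\Lambda]_\infty$ by
$$U(\lambda_jx)=\lambda_{\sigma_v(j)}x,\quad\text{where }x\in D_n\text{ and }v=(p(\lambda_1x),\dots,p(\lambda_Lx)).$$
We let $\beta=\alpha^U$.

The observable $(\chi,p,p')$ is $\alpha$-generating, so $\hR(\alpha)\leq t$. Let $\mathcal F$ be the $\beta$-invariant $\sigma$-algebra generated by $(\chi,p')$. It contains the $\sigma$-algebra of $Y$, hence
$$\pi_n\circ U=b\inv\cdot(\pi_n\circ\beta(b))$$
is $\mathcal F$-measurable. For $x\in D_n$ the points $\pi_n(\lambda_jx)$ are distinct, so together with the points $\pi_n(U\lambda_jx)$ they determine $\sigma_v$, and thus $v$. Therefore $c_U$ and $p$ are $\mathcal F$-measurable. By Lemma~\ref{lem:cocycle}, $\mathcal F$ is $\alpha$-invariant, so it is the whole $\sigma$-algebra. This proves that $\hR(\beta)\leq s$.

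We turn to the lower bounds. By the claim and Seward's theorem, the action on $Y$ has a finite generating observable $y$. Approximating $y$ by functions of the $\pi_m$, we get microstates for $y$ along the sofic approximation $\Sigma_1$ given by the quotients $\Gamma/N_m$. Lemma~\ref{lem:labels} with $w=(p,p')$ yields $h_{\Sigma_1}(\alpha)\geq t$.

The action $\beta$ factors onto the action $\beta_0$ on $Y\times A^\Gamma$ which is obtained by taking for $A'$ a single point. By what we just proved and by Lemma~\ref{lem:sofic}, $\beta_0$ has a finite generating observable $y_0$, and $h_{\Sigma_2}(\beta_0)\neq-\infty$ for some $\Sigma_2$. Since $c_U$ does not depend on the third coordinate, the $\beta$-translates of $p'$ are, conditionally on the first two coordinates, independent with the law of $p'$. Lemma~\ref{lem:labels} applied to $(y_0,p')$ yields $h_{\Sigma_2}(\beta)\geq s$. We conclude by letting $\Sigma$ interleave $\Sigma_1$ and $\Sigma_2$.
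\end{proof}

\begin{cor}\label{cor:top}
Let $\Gamma$ be as above and let $k\geq2$. There are two continuously orbit equivalent free actions of $\Gamma$ on the Cantor space whose maximal topological sofic entropies are $\log k$ and $0$.
\end{cor}
\begin{proof}
Take for $A$ a uniform space with $k$ points and for $A'$ a single point. The cocycles of $U$ and $U\inv$ are continuous, so the identity is a continuous orbit equivalence between $\alpha$ and $\beta$, which are everywhere free. Both actions have the same invariant probability measures, and these project onto the Haar measure of $Y$. For each of them, the above argument shows that $(\chi,p)$ is $\alpha$-generating and that $\chi$ is $\beta$-generating. So the sofic measure entropies are at most $\log k$ and $0$, and these bounds are attained by the product measure. By the variational principle \cite{KL11}, the topological $\Sigma$-entropy is the supremum of the $\Sigma$-entropies of the invariant measures.
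\end{proof}

\subsection{Sorting a Bernoulli shift}

We now go in the opposite direction. The edges of a Bernoulli shift are in random order, and by sorting them we turn this order into additional entropy.

\begin{thm}\label{thm:bernoulli}
Let $\alpha$ be a non-trivial Bernoulli shift of $\FF_r$ with finite base and let $R>0$. There is a slide $\beta$ of $\alpha$ such that for every sofic approximation $\Sigma$, either $h_\Sigma(\beta)=-\infty$ or $h_\Sigma(\beta)\geq R$.
\end{thm}
\begin{proof}
Write $a=a_1$, $b=a_2$, $T=\alpha(a)$ and $S=\alpha(b)$. Let $p$ be the coordinate at the identity, and let $\mathcal G$ be the $\sigma$-algebra generated by its $T$-translates. Lemma~\ref{lem:counter} applied to this factor of $T$ gives a finite integer-valued $\mathcal G$-measurable observable $q$ with $H(q)\geq2R+1$. Let $D\in\mathcal G$ be the base of a tower of height $L$ and measure at least $1/2$.

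For each word $v=(v_j)_{0\leq j<L}$ of values of $q$, let $\bar v$ be its non-decreasing rearrangement and fix a permutation $\sigma_v$ such that $v\circ\sigma_v=\bar v$. For $x\in D$ and $0\leq j<L$, put
$$w(x)=\big(q(ST^ix)\big)_{0\leq i<L}\quad\text{and}\quad U(T^jx)=T^{\sigma_{w(x)}(j)}x.$$
Outside $D$ we let $w$ and $\bar w$ be an extra symbol, and outside the tower we let $U$ be the identity. Let $\beta$ be the slide which replaces $S$ by $SU$.

Let $\mathcal Y$ be the $\beta$-invariant $\sigma$-algebra generated by $p$. It contains $\mathcal G$, and on $D$ we have $\bar w=(q\circ SUT^j)_{j<L}$. So $\mathcal Y$ is also generated by the $\beta$-translates of $y=(p,\bar w)$. By Lemma~\ref{lem:cocycle}, $(y,w)$ is $\beta$-generating.

The observables $q\circ ST^j$ are independent of each other and of $\mathcal G$, because they involve disjoint sets of coordinates. As $\bar w$ takes a number of values which is polynomial in $L$, we get
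$$H(w\mid y)\geq\mu(D)\big(LH(q)-O(\log L)\big)\geq R$$
for $L$ large. The following claim, along with its translates under $\beta$, shows that Lemma~\ref{lem:labels} applies to $\beta$, which will end the proof.

\begin{claim}
Conditionally on $\mathcal Y$ and on all the $w\circ\beta(g)$ with $g\neq1$, the observable $w$ is, on $D$, uniformly distributed among the rearrangements of $\bar w$.
\end{claim}

Let $v$ and $v'$ be rearrangements of each other, and let $\pi=\sigma_{v'}\sigma_v\inv$. Define a bijection $\theta$ of $\FF_r$ by $\theta(gba^j)=gba^{\pi(j)}$ whenever $0\leq j<L$ and the word $gba^j$ is reduced, all the other elements being fixed. Let $x\mapsto x'$ be the measure-preserving permutation of coordinates defined by $p(\alpha(\theta(g))x')=p(\alpha(g)x)$ for all $g$.

Assume that $w(x)=v$, and consider the bijection $\Theta:\alpha(g)x\mapsto\alpha(\theta(g))x'$ from the orbit of $x$ to that of $x'$. It preserves $p$ and commutes with all the generators other than $S$, so it preserves $q$ and $D$. It also commutes with $S$, except at the points $T^jx$ with $0\leq j<L$, where $\Theta(ST^jx)=ST^{\pi(j)}x'$. Hence it preserves $w$ at every point other than $x$, while $w(x')=v\circ\pi\inv=v'$. Moreover
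$$\Theta(SUT^jx)=\Theta(ST^{\sigma_v(j)}x)=ST^{\sigma_{v'}(j)}x'=SUT^jx'\quad(0\leq j<L),$$
so $\Theta$ commutes with $\beta$ everywhere.

Thus $x\mapsto x'$ sends $\{w=v\}$ into $\{w=v'\}$ and preserves all the $p\circ\beta(g)$, as well as the $w\circ\beta(g)$ for $g\neq1$. Its inverse is obtained by exchanging $v$ and $v'$, and the claim follows.
\end{proof}

\section{Rokhlin entropy and the \texorpdfstring{$f$}{f}-invariant}\label{sec:rokhlin}

\subsection{Lowering the entropy}

In the next proof, the $T_i$-edges leaving a long piece of $T_1$-orbit are permuted so that the labels at their endpoints spell a message. The original order of these labels then has to be recorded. But it is correlated with the labels of the piece, so it costs less than the message can hold, and the gain is the mutual information which appears in the definition of $F$. The message can only be read once the labels are known; Lemma~\ref{lem:counter} is used to get the decoding started.

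\begin{prop}\label{prop:lower}
Let $\alpha=(T_1,\dots,T_r)$ be a free action with $T_1$ ergodic, let $p$ be a finite generating observable and let $\epsilon>0$. There is an action $\beta$, obtained from $\alpha$ by $r-1$ periodic slides, such that
$$\hR(\beta)\leq\max(F(\alpha,p),0)+2\epsilon.$$
\end{prop}
\begin{proof}
Write $T=T_1$ and $F^+=\max(F(\alpha,p),0)$. By Lemma~\ref{lem:counter}, there are a set $B$ with $H(\one_B)<\epsilon$ and a finite observable $q$, measurable with respect to the $T$-translates of $B$, such that $H(q)\geq H(p)+2$. Let
$$w=(p,q),\qquad z=(p,\,w\circ T_2,\dots,w\circ T_r),\qquad h_p=h(T,p),\qquad h_z=h(T,z).$$
We have $h_p\leq H(p)-I(p;p\circ T_1)$ and $H(w\circ T_i\mid p)\leq H(w)-I(p;p\circ T_i)$, so
\begin{equation}\label{eq:budget}
h_z\leq h_p+\sum_{i=2}^rH(w\circ T_i\mid p)\leq F(\alpha,p)+(r-1)H(w).
\end{equation}

\emph{Typical names.} Let $\delta\in(0,1/2)$ be small and let $L$ be large. The $z$-name of $x$ is the word $\zeta(x)=(z(T^jx))_{0\leq j<L}$. It consists of a $p$-name and of a $(w\circ T_i)$-name for each $i\geq2$. Call a $z$-name \textbf{typical} if
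\begin{enumerate}[(i)]
\item its probability is at least $e^{-L(h_z+\delta)}$;
\item the probability of its $p$-name lies between $e^{-L(h_p+\delta)}$ and $e^{-L(h_p-\delta)}$;
\item each of its $(w\circ T_i)$-names has at least $e^{L(H(w)-\delta)}$ rearrangements, and its $(q\circ T_2)$-name has at least $e^{L(H(q)-\delta)}$ rearrangements.
\end{enumerate}
By the Shannon--McMillan theorem, the ergodic theorem and Stirling's formula, $\zeta(x)$ is typical with probability tending to $1$ as $L\to+\infty$. So there is a tower of height $L$ and measure at least $1-2\delta$ whose base $D$ consists of points with typical names. By (i) and (ii), at most $P=e^{L(h_p+\delta)}$ different $p$-names occur in typical names, and each of them occurs in at most $J=e^{L(h_z-h_p+2\delta)}$ typical names.

\emph{The code.} The \textbf{type} of a $z$-name is the list of the empirical distributions of its $(w\circ T_i)$-names. The number of types is polynomial in $L$. Fix the type $\tau$ of some typical name, and let $W_\tau$ be the set of all tuples $\omega=(\omega_2,\dots,\omega_r)$ of words of length $L$ with these empirical distributions. By (iii),
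$$\abs{W_\tau}\geq e^{L(r-1)(H(w)-\delta)}.$$
Let $\rho(\omega)$ be the word formed by the $q$-components of the letters of $\omega_2$. On $W_\tau$, the map $\rho$ takes $N\geq e^{L(H(q)-\delta)}\geq P$ values. Its fibres all have the same size, as one sees by permuting the letters of $\omega_2$. We allot disjoint sets of $\lfloor N/P\rfloor$ values of $\rho$ to the $p$-names which occur in typical names. Each of them thereby receives at least $\abs{W_\tau}/(2P)$ elements of $W_\tau$.

Let $M=\lceil2e^{L(F^++(r+2)\delta)}\rceil$. Inequality \eqref{eq:budget} gives $M\abs{W_\tau}/(2P)\geq J$. So there is an injective map
$$\zeta\mapsto(\omega(\zeta),m(\zeta))\in W_\tau\times\{1,\dots,M\},$$
defined on the typical names of type $\tau$, such that $\rho(\omega(\zeta))$ is allotted to the $p$-name of $\zeta$. We fix such a map for each $\tau$.

\emph{The slides.} For each typical $\zeta$ and each $i\geq2$, the word $\omega_i(\zeta)$ is a rearrangement of the $(w\circ T_i)$-name of $\zeta$. Choose a permutation $\sigma_{i,\zeta}$ which realises this rearrangement. For $x\in D$ and $0\leq j<L$ we let $U_i(T^jx)=T^{\sigma_{i,\zeta(x)}(j)}x$, and outside the tower we let $U_i$ be the identity. Then $U_i$ is periodic, its cocycle is bounded, and
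\begin{equation}\label{eq:message}
\big(w(T_iU_iT^jx)\big)_{0\leq j<L}=\omega_i(\zeta(x))\quad\text{for all }x\in D.
\end{equation}
We let $\beta=(T_1,T_2U_2,\dots,T_rU_r)$.

Define an observable $\chi$ as follows. On $D$, it is the pair formed by the type of $\zeta(x)$ and by $m(\zeta(x))$. On the rest of the tower it is an extra symbol, and outside the tower it equals $p$. The partition of $X$ into these three sets has arbitrarily small entropy, so for $\delta$ small enough and then $L$ large enough we have
$$H(\chi)\leq\frac{\log M+O(\log L)}L+\frac\epsilon2\leq F^++\epsilon.$$

\emph{Decoding.} It remains to prove that the $\beta$-invariant $\sigma$-algebra $\mathcal F$ generated by $(\one_B,\chi)$ is everything. Since $\mathcal F$ is $T$-invariant, $q$ is $\mathcal F$-measurable. By \eqref{eq:message} for $i=2$, so is the map $x\mapsto\rho(\omega(\zeta(x)))$ on $D$. Together with the type, it determines the $p$-name of $x$. So $p$ is $\mathcal F$-measurable on the tower, and hence everywhere.

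Now $w$ is $\mathcal F$-measurable, and by \eqref{eq:message} so is $x\mapsto\omega(\zeta(x))$ on $D$. Together with $\chi$, it determines $\zeta(x)$. Hence the cocycles of $U_2,\dots,U_r$ are $\mathcal F$-measurable, and $\mathcal F$ is $\alpha$-invariant by Lemma~\ref{lem:cocycle}. As $p$ is $\alpha$-generating, we are done.
\end{proof}

\subsection{Raising the entropy}

\begin{lem}\label{lem:relative}
Let $\beta$ be an ergodic action of $\FF_r$ of finite Rokhlin entropy. For every finite observable $q$, we have $\hR(\beta)\geq f(\beta)-F(\beta,q)$. In particular $\hR(\beta)\geq f(\beta)$.
\end{lem}
\begin{proof}
Let $p$ be generating of finite entropy. Since entropy is subadditive and mutual information is monotone, $f(\beta)\leq F(\beta,(p,q))\leq H(p)+F(\beta,q)$.
\end{proof}

\begin{prop}\label{prop:raise}
Let $\alpha=(T_1,\dots,T_r)$ be a free action with $T_1$ ergodic, and let $k\geq2$. There are a periodic slide $\beta$ of $\alpha$ and a finite observable $q$ such that $F(\beta,q)\leq2-\log k$.
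\end{prop}
\begin{proof}
Let $q$ be given by Lemma~\ref{lem:counter} for $T=T_1$, and let $\delta>0$. The observables $q$ and $q\circ T_2$ have the same law. So by the ergodic theorem, for $L$ large and for $x$ in a set of measure greater than $1-\delta$, there is a permutation $\sigma_x$ of $\{0,\dots,L-1\}$ such that
$$q(T_2T^{\sigma_x(j)}x)=q(T^jx)$$
for all but $\delta L$ values of $j$. We take for $\sigma_x$ the first such permutation in some fixed order. Choose a tower of height $L$ and measure at least $1-2\delta$ whose base $D$ lies in that set. Let $U(T^jx)=T^{\sigma_x(j)}x$ for $x\in D$ and $0\leq j<L$, let $U$ be the identity outside the tower, and let $\beta$ be the slide which replaces $T_2$ by $T_2U$.

Then $q\circ T_2U=q$ outside a set of measure $3\delta$, so $H(q\mid q\circ T_2U)\leq1$ if $\delta$ is small enough. We conclude that
\begin{align*}
F(\beta,q)&\leq H(q)-I(q;q\circ T)-I(q;q\circ T_2U)\\
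&=H(q\circ T\mid q)-H(q)+H(q\mid q\circ T_2U)\leq2-\log k.\qedhere
\end{align*}
\end{proof}

\subsection{The range of Rokhlin entropy}

\begin{thm}\label{thm:range}
Let $\alpha$ be a free ergodic action of $\FF_r$ of finite Rokhlin entropy. Then $\mathcal E(\alpha)$ is a subinterval of $[0,+\infty)$ whose infimum is $f^+=\max(f(\alpha),0)$. If $f(\alpha)>-\infty$, then $\mathcal E(\alpha)$ is unbounded.
\end{thm}
\begin{proof}
Let $\alpha'$ be a free action which is boundedly orbit equivalent to $\alpha$ through the identity map. Joining a finite $\alpha$-generating observable with the cocycles which express the $\alpha(a_i)$ in terms of $\alpha'$, we get a finite $\alpha'$-generating observable. So $\hR(\alpha')<+\infty$, and $f(\alpha')=f(\alpha)$ by Theorem~\ref{thm:BL}. Lemma~\ref{lem:relative} then gives $\hR(\alpha')\geq f^+$.

By Proposition~\ref{prop:ergodic}, finitely many periodic slides lead from $\alpha'$ to an action $\alpha''$ whose first generator is ergodic. Again $f(\alpha'')=f(\alpha)$, so for every $\epsilon>0$ there is a finite $\alpha''$-generating observable $p$ with $F(\alpha'',p)\leq f^++\epsilon$. By Proposition~\ref{prop:lower}, further periodic slides lead to an action of Rokhlin entropy at most $f^++3\epsilon$. Hence $\inf\mathcal E(\alpha)=f^+$, and by Proposition~\ref{prop:ivt} the set $\mathcal E(\alpha)$ contains $(f^+,\hR(\alpha')]$. Since $\alpha'$ is arbitrary, $\mathcal E(\alpha)$ is an interval.

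Finally, apply Proposition~\ref{prop:raise} to $\alpha''$. By Theorem~\ref{thm:BL} and Lemma~\ref{lem:relative}, the resulting action has Rokhlin entropy at least $f(\alpha)+\log k-2$, which is unbounded when $f(\alpha)>-\infty$.
\end{proof}

\section{Naive entropy}\label{sec:naive}

In this section we write $a=a_1$ and $b=a_2$. We build an action in which $a$ has zero entropy, because each random bit is repeated periodically along the $a$-orbits. We then slide $a$ along $b$ in such an unpredictable way that no fixed finite subset of the group meets many of these repetitions.

\subsection{A sparse subgroup}

Words are read from right to left. A \textbf{run} of a reduced word is a maximal non-empty subword which is a power of $a$.

Given an odd integer $M\geq3$, we build an infinite transitive $\FF_r$-set $C_M$ with root $o$ by describing its Schreier graph. Start with an $a$-cycle of length $M$ through $o$. Whenever a vertex $v$ at distance $d-1$ from $o$ does not yet have an image under some letter $s\in\{a_2^{\pm1},\dots,a_r^{\pm1}\}$, let $sv$ be a vertex of a new $a$-cycle of length $3^dM$. We obtain a tree of odd cycles, in which a cycle at distance $d$ from $o$ has length $3^dM$. Let $\Delta_M$ be the stabiliser of $o$. For $h\in\FF_r$, put
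$$W_M(h)=\sum\sqrt\ell,$$
where the sum is over the runs of $h$ whose length $\ell$ is greater than $M/2$.

\begin{lem}\label{lem:cactus}
\begin{enumerate}[(1)]
\item Every non-trivial $h\in\Delta_M$ has, for some $d\geq0$, a run which starts after exactly $d$ letters and whose length is greater than $3^dM/2$.
\item If $M$ is large enough, then $\displaystyle\sum_{h\in\Delta_M}(2\abs h+1)^2e^{-W_M(h)/2}<+\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Say that a run in a reduced path of $C_M$ is \textbf{long} if its length exceeds half the length of the cycle on which it is traced. A reduced path without long runs does not backtrack in the tree of cycles, and follows the shorter arc in each cycle. It is thus the unique geodesic between its endpoints.

A non-trivial $h\in\Delta_M$ traces a closed path from $o$, so it has a long run. If the first long run starts after $d$ letters, these letters trace a geodesic from $o$ which ends as it enters a cycle. That cycle has length $3^dM$, which proves (1).

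The parts of the path before, between and after the long runs are geodesics. So $h$ is determined by the list of the initial vertices and exponents of its long runs. A long run of length $\ell$ satisfies $\ell>M/2$, and it lies on a cycle of length less than $2\ell$ at distance at most $\log_3\ell$ from $o$. There are at most $(2r+1)^{\log_3\ell}\leq\ell^r$ such cycles, hence at most $4\ell^{r+1}$ long runs of length $\ell$, and they stay within distance $2\ell$ of $o$. If the long runs of $h\neq1$ have lengths $\ell_1,\dots,\ell_m$, we get $\abs h\leq5\sum_i\ell_i$, so $2\abs h+1\leq\prod_i(11\ell_i)$, while $W_M(h)\geq\sum_i\sqrt{\ell_i}$. The sum in (2) is therefore at most $\sum_{m\geq0}\theta^m$, where
$$\theta=\sum_{\ell>M/2}4\ell^{r+1}(11\ell)^2e^{-\sqrt\ell/2},$$
and $\theta<1$ for $M$ large.
\end{proof}

\subsection{The two actions}

Fix an odd $M\geq162$ for which item (2) holds and such that
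\begin{equation}\label{eq:M}
\tfrac13\ell^{3/4}-\log_3\ell\geq\sqrt\ell\quad\text{for all }\ell>M/2.
\end{equation}
For $k\geq0$ let $M_k=81^kM$. Let $Y$ be the profinite completion of $\FF_r$ with its Haar measure, and let $\alpha$ be the product of the translation action on $Y$ and of the shift actions on the other factors of
$$X=Y\times\prod_{k\geq0}\{0,1\}^{C_{M_k}}.$$
All the bits are independent. Those of level $k=0$ are uniform, and those of level $k\geq1$ equal $1$ with probability $3^{-k}$. The action $\alpha$ is free because the action on $Y$ is. It is ergodic because the sets $C_{M_k}$ are infinite and transitive, so that the product of the shifts is weakly mixing.

Let $\xi_k(x)$ be the bit of $x$ at the root of $C_{M_k}$. Note that $\xi_k\circ\alpha(g)$ and $\xi_k\circ\alpha(g')$ are the same coordinate of $X$ if $g'g\inv\in\Delta_{M_k}$, and are distinct coordinates otherwise. By the Borel--Cantelli lemma, we can define
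$$\xi=\sum_{k\geq1}\xi_k\mod2.$$
The homomorphism $\FF_r\to\Z/2\Z$ which sends each $a_i$ to $1$ extends to $Y$. It splits $X$ into \textbf{even} and \textbf{odd} points, which are exchanged by every generator. Let $A$ be the set of even points at which $\xi=1$, and let $V=I_{\alpha(b),A}$. We write $V(x)=\alpha(b^{c(x)})x$, so that $c(x)=\xi(x)$ when $x$ is even.

We let $\beta$ be the slide which replaces $\alpha(a)$ by $\alpha(a)V$, and we define the cocycle $\kappa$ by $\alpha(h)x=\beta(\kappa(h,x))x$.

\begin{lem}\label{lem:spread}
For all $g,h\in\FF_r$, we have $\abs{\kappa(h,\cdot)}\leq2\abs h$ and
$$\mu(\{x:\kappa(h,x)=g\})\leq e^{-W_M(h)}.$$
\end{lem}
\begin{proof}
Write $h=s_n\cdots s_1$ in reduced form and let $x_i=\alpha(s_i\cdots s_1)x$. As $V$ is an involution, $\alpha(a)=\beta(a)V$. So $\kappa(h,x)$ is obtained from $h$ by replacing each letter $s_i=a$ by $ab^{c(x_{i-1})}$ and each letter $s_i=a\inv$ by $b^{-c(x_i)}a\inv$. This gives the bound on the length.

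By Lemma~\ref{lem:slide}, no letter $a^{\pm1}$ disappears when this word is reduced. If $s_i$ and $s_{i+1}$ belong to the same run, the corresponding letters of $\kappa(h,x)$ are separated by $b^{c(x_i)}$ or by $b^{-c(x_i)}$, according to the sign of the run. The condition $\kappa(h,x)=g$ thus prescribes $c(x_i)$ for every such $i$.

We now condition on the $Y$-coordinate of $x$. Call $i$ a \textbf{site} if $x_i$ is even and $s_i,s_{i+1}$ belong to a run of length $\ell>M/2$. Such a run has at least $\ell/3$ sites, and the condition $\kappa(h,x)=g$ prescribes $\xi(x_i)$ at each of them. The \textbf{level} of these sites is the least $k$ such that $\ell\leq M_k/2$. Then $k\geq1$ and $81^k<162\ell/M\leq\ell$, so that $3^{-k}\geq\ell^{-1/4}$.

A site $i$ of level $k$ is \textbf{spoiled} if $s_j\cdots s_{i+1}\in\Delta_{M_k}$ for some $j>i$. In this case, apply Lemma~\ref{lem:cactus}(1) to that subword. We cannot have $d=0$, since the run containing $s_{i+1}$ has length at most $M_k/2$. So for some $d\geq1$, the letter $s_{i+d+1}$ starts a run of $h$ of length $\ell'>3^dM/2$, and in particular $d\leq\log_3\ell'$. Hence the number of spoiled sites is at most $\sum\log_3\ell'$, where the sum is over the runs of $h$ of length $\ell'>M/2$.

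If a site $i$ of level $k$ is not spoiled, the bit $\xi_k(x_i)$ is a summand of $\xi(x_i)$ which does not appear in any $\xi(x_j)$ with $j>i$. So conditionally on all these $\xi(x_j)$, the variable $\xi(x_i)$ takes its prescribed value with probability at most $1-3^{-k}\leq\exp(-\ell^{-1/4})$. We multiply these bounds, starting from the last site. Since each spoiled site removes at most $1$ from the sum in the exponent, the probability that $\kappa(h,x)=g$ is at most
$$\exp\Big(-\sum\big(\tfrac13\ell^{3/4}-\log_3\ell\big)\Big),$$
the sum being over the runs of length $\ell>M/2$. We conclude by \eqref{eq:M}.
\end{proof}

Let $\lambda$ be the left regular representation of $\FF_r$. Haagerup's inequality \cite[Lem.~1.4]{Haagerup} states that $\norm{\lambda(\varphi)}\leq(n+1)\norm\varphi_2$ whenever $\varphi$ is supported on the sphere of radius $n$. It follows that $\norm{\lambda(\varphi)}\leq(n+1)^2\norm\varphi_2$ whenever $\varphi$ is supported on the ball of radius $n$.

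\begin{thm}\label{thm:naive}
The free ergodic actions $\alpha$ and $\beta$ are boundedly orbit equivalent, the naive entropy of $\alpha$ is zero, and that of $\beta$ is infinite.
\end{thm}
\begin{proof}
The first statement is Lemma~\ref{lem:slide}. The orbits of $a$ in the sets $C_{M_k}$ are finite. So an observable which only depends on finitely many bits and on a finite quotient of $Y$ is fixed by a power of $\alpha(a)$. These observables generate the $\sigma$-algebra, hence $\alpha(a)$ has zero entropy. Taking $K=\{1,a,\dots,a^{n-1}\}$ in the definition, we see that $\alpha$ has zero naive entropy.

For $h\in\Delta_M$, let $\varphi_h$ be the law of $\kappa(h,\cdot)$. By Lemma~\ref{lem:spread}, it is supported on the ball of radius $2\abs h$ and $\norm{\varphi_h}_2\leq e^{-W_M(h)/2}$. Haagerup's inequality and Lemma~\ref{lem:cactus}(2) yield
$$C:=\sum_{h\in\Delta_M}\norm{\lambda(\varphi_h)}<+\infty.$$
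Let $K\subseteq\FF_r$ be finite and non-empty. Let $N(x)$ be the number of $\alpha(\Delta_M)$-orbits which meet $\beta(K)x$, and let $Q(x)$ be the number of pairs $(g,g')\in K^2$ such that $\beta(g)x$ and $\beta(g')x$ lie in the same $\alpha(\Delta_M)$-orbit. Then
$$\int_XQ\,d\mu=\sum_{h\in\Delta_M}\sum_{g,g'\in K}\varphi_h(g'g\inv)=\sum_{h\in\Delta_M}\langle\lambda(\varphi_h)\one_K,\one_K\rangle\leq C\abs K.$$
The Cauchy--Schwarz inequality gives $N\geq\abs K^2/Q$, so $\int_XN\,d\mu\geq\abs K/C$ by Jensen's inequality.

The cocycle of $V$ does not depend on the bits of level $0$. So conditionally on all the other coordinates, the family $(\xi_0(\beta(g)x))_{g\in K}$ consists of $N(x)$ independent uniform bits, with repetitions. Therefore
$$H\big((\xi_0\circ\beta(g))_{g\in K}\big)\geq\log2\int_XN\,d\mu\geq\frac{\log2}C\abs K.$$
The naive entropy of $\beta$ is thus positive, hence infinite.
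\end{proof}

\section{Further remarks and questions}\label{sec:further}

Boundedly orbit equivalent actions have conjugate $\LL^1$ full groups, with bi-Lipschitz equivalent metrics. For ergodic $\Z$-actions the $\LL^1$ full group determines the entropy \cite{LM1}, and for free ergodic actions of finitely generated groups it detects whether the Rokhlin entropy is finite \cite{LM2}. Theorem~\ref{thm:pairs} shows that for free groups it does not detect whether this entropy is zero.

Theorem~\ref{thm:range} leaves two points undecided.

\begin{qu}
For which actions $\alpha$ does $\mathcal E(\alpha)$ contain its infimum? What is its supremum when $f(\alpha)=-\infty$?
\end{qu}

All our constructions use a free product decomposition, while the groups covered by \cite{KL21,KL23} have vanishing first $\ell^2$-Betti number. Surface groups lie between the two classes.

\begin{qu}
Is there a one-ended finitely generated group for which bounded orbit equivalence does not preserve Rokhlin entropy? Is the fundamental group of a closed surface of genus at least two an example?
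\end{qu}

\end{document}
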